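\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\csp}{\operatorname{CSP}}
\newcommand{\inv}{\operatorname{Inv}}
\newcommand{\sig}{\operatorname{Sig}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\I}{\mathcal P}
\newcommand{\cl}[1]{\mathsf{#1}}
\newcommand{\NC}{\mathsf{NC}^2}
\newcommand{\FNC}{\mathsf{FNC}^2}
\newcommand{\FNL}{\mathsf{FL}^{\mathsf{NL}}}

\title{Horn-Free Constraints are Parallelizable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the constraint satisfaction problem (CSP) of a language over a finite domain is in $\NC$ unless the language can simulate Horn satisfiability by a primitive positive construction, in which case the problem is known to be $\cl P$-hard. In particular, constraints invariant under a generalized majority-minority operation, or under any edge operation, can be solved in $\NC$. The same method shows that a language which avoids the known algebraic obstructions to membership in $\cl{NL}$, or in $\cl L$, has its CSP in that class.
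\end{abstract}

\section{Introduction}

Propositional satisfiability, graph colouring and the solvability of equations over a finite field all ask whether some variables can be given values that meet a list of local requirements. The constraint satisfaction problem (CSP) is the general form of this question. Fixing the set $\Gamma$ of relations in which the requirements may be written gives a problem $\csp(\Gamma)$, whose complexity is governed by the operations that preserve $\Gamma$.

Dalmau~\cite{Dal} proved that $\csp(\Gamma)$ is solvable in polynomial time when $\Gamma$ is invariant under a generalized majority-minority (GMM) operation. This joined two earlier tractable cases, those of near-unanimity and of Mal'tsev operations. His theorem was extended to edge operations, that is, to languages with few subpowers~\cite{BIMMVW,IMMVW}, and the dichotomy theorem of Bulatov~\cite{Bul} and Zhuk~\cite{Zhuk} has since identified all the tractable languages. What remains to be improved is therefore the upper bound. The algorithms just mentioned are sequential: they add one constraint, or shrink one domain, at a time.

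Three problems are known to obstruct better bounds. Horn satisfiability is $\cl P$-complete, linear equations modulo a prime $p$ are $\cl{Mod}_p\cl L$-complete, and directed reachability is $\cl{NL}$-complete. Larose and Tesson~\cite{LT} gave algebraic conditions under which a language simulates each of them. It has been an open question whether these are the only obstructions to membership in $\cl{NC}$, $\cl{NL}$ and $\cl L$; see~\cite{BM} for a recent account.

The answer is positive on two-element domains~\cite{ABISV}. On larger domains the closest results concern the two ingredients of GMM operations separately. Near-unanimity problems are in $\cl{NL}$, by a theorem of Barto, Kozik and Willard~\cite{BKW} that extends the majority case~\cite{DK}. By a theorem of Kazda~\cite{Kaz}, they are in $\cl L$ if Hagemann--Mitschke operations are also present. Bodirsky and Moorhead~\cite{BM} placed conservative Mal'tsev problems in $\oplus\cl L$, and a recent preprint of Delic and Syed~\cite{DS} announces the bound $\cl{DET}\subseteq\NC$ for all Mal'tsev problems. To our knowledge, even GMM problems were not known to be in $\cl{NC}$.

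In this paper we answer the question for all three classes. Every language that cannot simulate Horn satisfiability has its CSP in $\NC$. If it cannot simulate linear equations either, the problem is in $\cl{NL}$. If moreover it cannot simulate directed reachability, the problem is in $\cl L$. The algorithms also produce a solution. For the upper bounds the language may be infinite, as in~\cite{Dal}. We do not prove the stronger conjectures that the last two classes are definable in linear and in symmetric Datalog, and we make no attempt to optimize the polynomials, whose degrees depend on the language.

In the terminology of~\cite{Dal}, we show that every such problem is a hybrid of near-unanimity and Mal'tsev problems, and that a bounded number of parallel rounds suffices to separate them. Our starting point is a reduction of Mar\'oti~\cite{Mar,MMMP}. From a binary term he builds an auxiliary instance whose solutions are unary maps preserving the constraints, and he uses such a map to retract the instance. We add two things. First, we substitute values into a term one argument at a time. This lets \emph{every} variable of a given kind make progress in the same round, either by a retraction or by a restriction to a subalgebra. Second, the auxiliary instance may use constants in its operations. We show that, in the absence of Horn clauses, these constants make it simpler even when its domains are no smaller. The arguments about permutations and nilpotent maps are in the spirit of tame congruence theory~\cite{HM}.

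For the near-unanimity case we use~\cite{BKW,Kaz}, together with Zhuk's strong subalgebras~\cite{Strong}. For the Mal'tsev case we give a proof that does not depend on~\cite{DS}. It uses the compact representations of Bulatov and Dalmau~\cite{BD}. Its plan, to impose an independent set of constraints so that all the others shrink, is modelled on parallel algorithms for permutation groups~\cite{Luks,AKV}.

\section{Preliminaries}

We write $[n]$ for $\{1,\dots,n\}$.

\begin{defi}
An \emph{instance} $\I$ consists of a finite set of variables, a finite domain $D_v$ for each variable $v$, and a list of constraints $((u_1,\dots,u_k),S)$, where $S\subseteq D_{u_1}\times\dots\times D_{u_k}$ is given as a list of tuples. A \emph{solution} is a tuple $w\in\prod_v D_v$ with $(w_{u_1},\dots,w_{u_k})\in S$ for every constraint. For a set $\Gamma$ of relations on a finite set $A$, $\csp(\Gamma)$ is the problem of deciding whether an instance with domain $A$ and relations from $\Gamma$ has a solution.
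\end{defi}

All our algebras are finite and \emph{idempotent}: every operation satisfies $f(x,\dots,x)=x$. Thus singletons are subuniverses. We use the same letter for an algebra and its universe.

\begin{defi}
A \emph{family} $\F$ is a finite set of algebras in a common, possibly infinite, signature. Terms that agree on all members are identified. In an instance of $\csp(\F)$, every $D_v$ is a member of $\F$ and every constraint relation is a subuniverse of the corresponding product.
\end{defi}

For an idempotent operation $\varphi$ on $A$, the problem $\csp(\inv(\varphi))$ studied in~\cite{Dal} is $\csp(\{(A;\varphi)\})$.

\begin{exa}[\bf Near-unanimity and Mal'tsev operations]
An operation $f$ of arity at least $3$ is \emph{near-unanimity} (NU) if $f(x,\dots,x,y,x,\dots,x)=x$ for every position of $y$. An algebra is NU if it has an NU term. A ternary operation $m$ is \emph{Mal'tsev} if $m(y,x,x)=m(x,x,y)=y$.
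\end{exa}

\begin{exa}[\bf GMM and edge operations]\label{ex:gmm}
An operation $\varphi$ of arity at least $3$ is \emph{GMM} if on each two-element subset it satisfies either the NU identities or $\varphi(y,x,\dots,x)=\varphi(x,\dots,x,y)=y$. An \emph{edge} operation satisfies
\[e(y,y,x,\dots,x)=e(y,x,y,x,\dots,x)=x,\]
and also $e(x,\dots,x,y,x,\dots,x)=x$ whenever $y$ is in position $4$ or later. An algebra has few subpowers if and only if it has an edge term, and every algebra with a GMM term has one~\cite{BIMMVW}.
\end{exa}

A \emph{minor} of $f$ is an operation of the form $f(x_{\pi(1)},\dots,x_{\pi(n)})$. A \emph{minion homomorphism} is a map between clones that preserves arities and commutes with taking minors. It preserves \emph{height-one} identities, which are equations between minors. By idempotence, the NU, Mal'tsev and edge identities can be written in this form.

\begin{defi}
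An algebra is \emph{Horn-free} if there is no minion homomorphism from its clone of term operations to that of the semilattice $(\{0,1\};\vee)$. We consider three conditions on a family.
\begin{itemize}
\item[(H)] Every member is Horn-free.
\item[(W)] There are terms $f,g$ of arities $3$ and $4$ such that all seven expressions $f(x,\dots,y,\dots,x)$ and $g(x,\dots,y,\dots,x)$ with a single $y$ are equal.
\item[(P)] There are Hagemann--Mitschke terms $p_1,\dots,p_r$, that is, $x=p_1(x,y,y)$, $p_i(x,x,y)=p_{i+1}(x,y,y)$ for $i<r$, and $p_r(x,x,y)=y$.
\end{itemize}
\end{defi}

The identities in (P) and the edge identities cannot be satisfied by joins of variables, so each of them implies (H). For a single algebra, (W) says that the variety it generates is congruence meet-semidistributive, or equivalently omits types $\mathbf 1,\mathbf 2$~\cite{KKVW,HM}. Condition (P) says that it omits types $\mathbf 1,\mathbf 4,\mathbf 5$~\cite{HM}.

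We use the function classes $\cl{FL}\subseteq\FNL\subseteq\FNC$: logarithmic space, logarithmic space with an $\cl{NL}$ oracle, and logspace-uniform circuits of polynomial size and depth $O(\log^2 n)$. Each is closed under composition and under applying a function to all entries of a list. The $0/1$-valued functions in $\FNL$ are those of $\cl{NL}$, by the Immerman--Szelepcs\'enyi theorem. A family is \emph{$\C$-solvable} if some function in $\C$ maps each of its instances to a solution, or to ``no'' when there is none. The family is always fixed, and ``bounded'' means bounded in terms of it.

Our main result is the following.

\begin{thm}\label{main}
Let $\F$ be a family.
\begin{enumerate}
\item If $\F$ satisfies {\rm(H)}, then it is $\FNC$-solvable.
\item If $\F$ satisfies {\rm(H)} and {\rm(W)}, then it is $\FNL$-solvable.
\item If $\F$ satisfies {\rm(W)} and {\rm(P)}, then it is $\cl{FL}$-solvable.
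\end{enumerate}
\end{thm}

Sections~\ref{poles} and~\ref{reps} prepare the algebra, and Section~\ref{proof} contains the proof.

\section{Poles and Units}\label{poles}

Fix a family $\F$. For a binary term $t$ write $t_a(x)=t(a,x)$ and $\bar t(x,y)=t(y,x)$. The binary terms form a finite monoid under
\[(t\cdot u)(x,y)=t(x,u(x,y)),\qquad\text{so that }(t\cdot u)_a=t_a\circ u_a .\]
Its identity is the second projection and its zero is the first projection. We call $t$ \emph{stable} if $t\cdot t=t$, and write $t^\omega$ for the stable power of $t$.

The $i$th \emph{defect} of a term $f$ is the binary term $f^{(i)}(x,y)=f(x,\dots,x,y,x,\dots,x)$, with $y$ in position $i$.

\begin{defi}
Let $D\in\F$ and $a\in D$.
\begin{itemize}
\item $a$ is a \emph{pole} of $t$ if $t_a$ is a permutation of $D$.
\item $t$ \emph{vanishes} on $D$ if $t^\omega$ is the first projection on $D$.
\item $D$ is \emph{reducible} if some binary term has no pole in $D$ and does not vanish on $D$.
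\item $a$ is a \emph{unit} if some term $q$ satisfies $q(a,x)=q(x,a)=x$ for all $x\in D$.
\item $a$ is \emph{absorbing} if some term $f$ satisfies $f^{(i)}(a,x)=a$ for all $i$ and all $x\in D$.
\end{itemize}
\end{defi}

The poles of $t\cdot u$ are the common poles of $t$ and $u$. If $|D|>1$, a term that vanishes on $D$ has no pole there. If $q$ witnesses a unit then so does $q^\omega$, so we may take $q$ stable.

\begin{lem}\label{star}
Let $D\in\F$ and let $f$ be a term.
\begin{enumerate}
\item[(a)] Let $a\in D$. If $w_a$ has a constant power for every product $w$ of defects of $f$, then $a$ is absorbing. If all these products vanish on $D$, then $D$ is NU.
\item[(b)] One term witnesses all the absorbing elements of $D$, and one term is NU on all the NU members of $\F$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f*g$ be the term obtained by substituting copies of $g$, in disjoint sets of variables, for the variables of $f$. Its defects are the products $f^{(i)}\cdot g^{(j)}$. Taking such a product of the individual witnesses proves (b).

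In (a), the maps $w_a$ form a finite semigroup whose only idempotent is its zero, the constant map $a$. In such a semigroup every sufficiently long product is zero. Hence every sufficiently long product $f*\dots*f$ witnesses that $a$ is absorbing. For the second statement, apply this to all $a$ at once.
\end{proof}

\begin{lem}\label{pole}
Let $t$ be stable and $D\in\F$.
\begin{enumerate}
\item[(a)] If $t$ is not the first projection on $D$, then $x\mapsto t(x,b)$ is not injective for some $b\in D$.
\item[(b)] If $a\in D$ is a pole of $t$ and $a'\in D$ is a pole of $\bar t$, then $a=a'$ and $a$ is a unit.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $b=t(a,c)\neq a$, then $t(a,b)=b=t(b,b)$.

(b) The map $t_a$ is the identity, so $t(a,a')=a'=t(a',a')$. Since $x\mapsto t(x,a')$ is injective, $a=a'$. Put $q=\bar t^{\,\omega}$. Then $q_a$ is the identity. Also $\bar t_x$ sends both $a$ and $x$ to $x$, so $q(x,a)=x$.
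\end{proof}

The next two lemmas describe the Horn-free algebras that are not reducible. The first says that a unit becomes absorbing once it may be used as a constant.

\begin{lem}\label{tame}
Let $D\in\F$ be Horn-free and not reducible, with $|D|>1$, and let $a\in D$ be a unit. Then there is a term $f(x_0,x_1,\dots,x_n)$ such that $w(x_1,\dots,x_n)=f(a,x_1,\dots,x_n)$ satisfies
\[w(x,\dots,x)=x,\qquad w(a,\dots,a,x,a,\dots,a)=a\]
for all $x\in D$ and all positions of $x$.
\end{lem}

\begin{proof}
An \emph{$a$-polynomial} is an operation on $D$ obtained from a term by substituting $a$ for some variables. Each of them maps $(a,\dots,a)$ to $a$. The unary ones are the maps $h_a$, for $h$ a binary term. If one of these is a permutation, its inverse is one of its powers and so is again an $a$-polynomial.

Let $q$ be a stable term witnessing that $a$ is a unit. Its only pole in $D$ is $a$, since a pole $c$ satisfies $c=q(c,a)=a$. If $h_a$ is not a permutation, then $q\cdot h$ has no pole in $D$ and therefore vanishes on $D$. As $(q\cdot h)_a=h_a$, we conclude:
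\begin{equation}\label{local}
\text{a unary $a$-polynomial is a permutation or has a power with constant value $a$.}
\end{equation}

For a $k$-ary term $g$ and $X\subseteq[k]$, substitute $x$ for the variables in $X$ and $a$ for the others. Put $g^\flat(X)=1$ if the resulting map is a permutation, and $g^\flat(X)=0$ otherwise. We view $g^\flat$ as a $k$-ary Boolean function. Then $g\mapsto g^\flat$ commutes with taking minors, and $g^\flat([k])=1$. Since $D$ is Horn-free, some $g^\flat$ is not the join of the variables $i$ with $g^\flat(\{i\})=1$. So one of two cases holds.

\smallskip\noindent\emph{Case 1. There is $X$ with $g^\flat(X)=1$ and $g^\flat(\{i\})=0$ for all $i\in X$.}

Substitute $a$ outside $X$ and compose with the inverse of the permutation given by $X$. We get an idempotent $a$-polynomial $w'$, and $a$ is not a pole of any of its defects. By~\eqref{local} and Lemma~\ref{star}(a), $a$ is absorbing in the algebra $(D;w')$. A term of that algebra witnessing this is the required $w$.

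\smallskip\noindent\emph{Case 2. There are $X$ and $i\in X$ with $g^\flat(\{i\})=1$ and $g^\flat(X)=0$.}

Substitute $x$ at $i$, $y$ on $X\setminus\{i\}$ and $a$ elsewhere, and compose with the inverse of the permutation given by $\{i\}$. We get an $a$-polynomial $s_1(x,y)$ such that $s_1(x,a)=x$ and $\eta(x)=s_1(x,x)$ is not a permutation. Define
\[s_{j+1}(x,y)=s_1(s_j(x,y),s_j(y,y)).\]
By induction, $s_j(x,a)=x$ and $s_j(x,x)=\eta^j(x)$. By~\eqref{local} there is $j$ with $s_j(x,x)=a$ for all $x$. Put $x\ominus y=s_j(q(x,y),y)$. Then
\[x\ominus a=x,\qquad x\ominus x=a,\qquad a\ominus y=a .\]
Hence $w(x,y)=x\ominus(x\ominus y)$ satisfies $w(x,x)=x$ and $w(x,a)=w(a,x)=a$.
\end{proof}

\begin{exa}
Let $D=(\{0,1\};\,x\wedge(y\vee z))$. This algebra is Horn-free and has no edge term. The element $1$ is a unit, witnessed by $x\wedge y$, and it is not absorbing. Substituting $1$ for $x$ gives $w=y\vee z$.
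\end{exa}

\begin{lem}\label{malt}
Let $D\in\F$ be Horn-free, not reducible and not NU, and suppose that all its units are absorbing. For every ternary term $m$ there is a term $m'$ that is Mal'tsev on $D$ and on every member of $\F$ on which $m$ is Mal'tsev.
\end{lem}

\begin{proof}
We first show that $D$ has no absorbing element. Suppose $z$ is one, and let $f$ witness all of them. By Lemma~\ref{star}(a), some product $w$ of defects of $f$ does not vanish on $D$. Then $t=w^\omega$ has a pole $a\in D$. Since $t_c$ is constant for every absorbing $c$, the element $a$ is not absorbing. For $y\neq z$ we have $\bar t_y(z)=z$, so $\bar t$ does not vanish on $D$ and has a pole there too. By Lemma~\ref{pole}(b), $a$ is a unit, a contradiction.

So $D$ has no units. If $v$ does not vanish on $D$, then $v^\omega$ has a pole in $D$, and by Lemma~\ref{pole}(b) $\overline{v^\omega}$ has none. Therefore
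\begin{equation}\label{flip}
\text{if $v$ does not vanish on $D$, then $\overline{v^\omega}$ vanishes on $D$.}
\end{equation}

Call a position $i$ of a term $f$ \emph{active} if $f^{(i)}$ does not vanish on $D$. Every term has an active position. Otherwise its defects, and hence their products, would have no poles in $D$. All these products would then vanish, and $D$ would be NU.

Suppose that every term had exactly one active position. Let $i$ be that of $f$, let $g=f(x_{\pi(1)},\dots,x_{\pi(n)})$, and let $j\neq\pi(i)$. Substitute into $f$ the variable $x$ at $i$, $y$ on $\pi^{-1}(j)$, and $z$ elsewhere. The first position of the resulting ternary term is active, so its second defect, which is $g^{(j)}$, vanishes. Thus the active position of $g$ is $\pi(i)$. Sending each term to the projection on its active position is then a minion homomorphism, which contradicts Horn-freeness. So some term has two active positions. Identifying its other variables, we obtain a ternary term whose first and third positions are active.

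We next turn any such ternary term $f$ into one that is Mal'tsev on $D$ and wherever $f$ is. Write $u=f^{(1)}$, $v=f^{(3)}$ and $t=v^\omega=v^N$, and define
\[g_1(x,y,z)=f(x,y,v^{N-1}(y,z)),\qquad g_{j+1}(x,y,z)=g_1(g_j(x,y,z),g_j(y,y,z),z).\]
By induction,
\[g_j(y,y,z)=\bar t^{\,j}(z,y),\qquad g_j(x,y,y)=u^j(y,x).\]
In particular $g_j$ is Mal'tsev wherever $f$ is. By~\eqref{flip} we can choose $j$ so that $g_j(y,y,z)=z$ on $D$, and $u^j$ still does not vanish on $D$. Now apply the same construction to $g_j(z,y,x)$. It makes the third defect the second projection on $D$. It replaces the first defect, which already is the second projection on $D$, by a power of itself. The result is Mal'tsev on $D$.

If the first and third positions of $m$ are both active, this construction gives $m'$. Otherwise $t=(m^{(i)})^\omega$ is the first projection on $D$ for some $i\in\{1,3\}$, and it is the second projection wherever $m$ is Mal'tsev. Take a term $m_D$ that is Mal'tsev on $D$ and put $m'=t(m_D,m)$.
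\end{proof}

\section{Representations and Primitive Pairs}\label{reps}

In this section every algebra has a single operation $m$, which is Mal'tsev. We use the following standard facts~\cite{FM}.
\begin{itemize}
\item Congruences permute, and so form a modular lattice. Every reflexive subuniverse of $A^2$ is a congruence of $A$.
\item The commutator $[\alpha,\beta]$ is symmetric, distributes over joins, lies below $\alpha\wedge\beta$, and is compatible with quotients. The \emph{centralizer} of $\alpha$ is the largest $\gamma$ with $[\alpha,\gamma]=0$.
\item A simple algebra with more than one element is either isomorphic to $(\mathbb Z_p;x-y+z)$ for a prime $p$, or \emph{polynomially complete}, meaning that every operation on it is a polynomial~\cite{Wer,Gumm}.
\end{itemize}
An algebra is \emph{subdirectly irreducible} if it has a least nonzero congruence, its \emph{monolith}.

Let $R\le A_1\times\dots\times A_n$. Following~\cite{BD}, we say that tuples $r,r'$ \emph{witness} $(i,a,b)$ if they agree on $[i-1]$, $r_i=a$ and $r'_i=b$. We allow $a=b$. The \emph{signature} $\sig R$ is the set of triples witnessed in $R$. A \emph{representation} of $R$ is a subset that witnesses all of them. We always keep just one pair for each triple, so representations have $O(n)$ tuples. If $g,g'$ witness $(i,a,b)$ and $u\in R$ has $u_i=a$, then
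\begin{equation}\label{transfer}
\text{$u$ and $m(u,g,g')$ witness $(i,a,b)$.}
\end{equation}

\begin{lem}\label{gen}
A representation $F$ of $R$ generates $R$. For each $j$, the pairs of tuples of $F$ that agree on $[j]$ generate $\theta_j=\{(r,r')\in R^2: r,r'\text{ agree on }[j]\}$.
\end{lem}

\begin{proof}
The first statement is from~\cite{BD}: starting at any tuple of $F$, we reach a given $r\in R$ by correcting the coordinates $1,\dots,n$ in turn with~\eqref{transfer}. For $(r,r')\in\theta_j$, start at $(r,r)$, which is generated by pairs $(g,g)$. Then correct the coordinates $i>j$ of the second tuple, using $m((r,u),(g,g),(g,g'))=(r,m(u,g,g'))$.
\end{proof}

Part (a) of the next lemma is the usual argument for J\'onsson's lemma in modular varieties~\cite[Chapter 10]{FM}.

\begin{lem}\label{jon}
Let $C$ be subdirectly irreducible, with monolith $\mu$ whose centralizer is $\gamma$.
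\begin{enumerate}
\item[(a)] Let $\pi:Y\to C$ be a surjective homomorphism. Let $(\eta_i)_{i\in J}$ be congruences of $Y$ whose meet is below $\ker\pi$, with $J$ minimal for this property. Then $J\ne\emptyset$ and $\eta_i\le\pi^{-1}(\gamma)$ for all $i\in J$.
\item[(b)] Suppose $\gamma=0$. If $g_1,\dots,g_n:Y\to C$ are surjective homomorphisms with distinct kernels, then the image $X$ of $Y$ in $C^n$ is closed under replacing any coordinate by a $\mu$-related element.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $\kappa=\ker\pi$. Since $|C|>1$, $J$ is nonempty. Let $\delta=\bigwedge_{j\neq i}\eta_j$. Then $[\delta,\eta_i]\le\delta\wedge\eta_i\le\kappa$, so $[\delta\vee\kappa,\eta_i\vee\kappa]\le\kappa$. By minimality $\delta\not\le\kappa$, so $\delta\vee\kappa\ge\pi^{-1}(\mu)$. Hence $(\eta_i\vee\kappa)/\kappa$ centralizes the monolith.

(b) The kernels are distinct and have the same number of classes, so none is below another. By (a), $\bigwedge_{j\ne i}\ker g_j\not\le\ker g_i$. Thus the pairs $(y_i,y'_i)$, for $y,y'\in X$ agreeing outside $i$, form a nonzero congruence of $C$. It contains $\mu$. Given $x\in X$ and $b\mathrel\mu x_i$, take such $y,y'$ with $(y_i,y_i')=(x_i,b)$, and form $m(x,y,y')$.
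\end{proof}

A pair $(A,B)$ is \emph{primitive} if $B$ is a nonempty maximal proper subuniverse of $A$ and is not a union of classes of any nonzero congruence. Then $B$ meets every class of every nonzero congruence, since the classes that it meets form a larger subuniverse. We call $B$ a \emph{transversal} of a congruence if it meets each class exactly once. The following is the analogue of Baer's three types of primitive groups.

\begin{lem}\label{prim}
Let $(A,B)$ be primitive, let $\alpha$ be a minimal nonzero congruence of $A$, and let $\gamma$ be its centralizer. One of the following holds.
\begin{enumerate}
\item[(I)] $\gamma=0$, and $A$ is subdirectly irreducible with monolith $\alpha$.
\item[(II)] $\gamma=\alpha$, $A$ is subdirectly irreducible with monolith $\alpha$, and $B$ is a transversal of $\alpha$.
\item[(III)] $\alpha\wedge\gamma=0$, and $B$ is a transversal of both $\alpha$ and $\gamma$. The algebra $B$ is subdirectly irreducible with monolith $\mu=(\alpha\vee\gamma)\cap B^2$, and the centralizer of $\mu$ in $B$ is $0$.
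\end{enumerate}
\end{lem}

\begin{proof}
We recall why $m$ is a homomorphism on the algebra of triples $x\mathrel\alpha y\mathrel\gamma z$. Let $f$ be a term, let $\mathbf x\mathrel\alpha\mathbf y\mathrel\gamma\mathbf z$ componentwise, and put $c=f(m(\mathbf x,\mathbf y,\mathbf z))$. The polynomial
\[P(\mathbf u,\mathbf v)=m\bigl(m(f(\mathbf u),f(\mathbf y),f(\mathbf v)),\,f(m(\mathbf u,\mathbf y,\mathbf v)),\,c\bigr)\]
takes the value $c$ at $(\mathbf y,\mathbf y)$, $(\mathbf y,\mathbf z)$ and $(\mathbf x,\mathbf y)$. By the term condition for $[\alpha,\gamma]=0$, it does so at $(\mathbf x,\mathbf z)$. This says that $m(f(\mathbf x),f(\mathbf y),f(\mathbf z))=c$.

Consequently
\[\delta=\{(x,m(x,b,b')): b,b'\in B,\ x\mathrel\alpha b\mathrel\gamma b'\}\]
is a subuniverse of $A^2$. It is reflexive, because $B$ meets every $\alpha$-class, so it is a congruence. The set $B$ is a union of its classes, so $\delta=0$. Taking $x=b$ shows that no two distinct elements of $B$ are $\gamma$-related.

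Suppose $\gamma\ne0$. Then $B$ is a transversal of $\gamma$. As $B$ also meets every class of any nonzero congruence below $\gamma$, the congruence $\gamma$ is minimal. So $\gamma=\alpha$ or $\alpha\wedge\gamma=0$.

A congruence that does not contain $\alpha$ meets it in $0$, and so lies below $\gamma$. This gives (I) when $\gamma=0$ and (II) when $\gamma=\alpha$.

In the remaining case, apply the argument above to the minimal congruence $\gamma$, whose centralizer contains $\alpha$. It shows that $B$ is a transversal of $\alpha$ too. By modularity, $(\alpha\vee\gamma)/\gamma$ is a minimal nonzero congruence of $A/\gamma\cong B$. If $[\beta,\alpha\vee\gamma]\le\gamma$, then $[\beta,\alpha]\le\alpha\wedge\gamma=0$, so $\beta\le\gamma$. Hence this minimal congruence has centralizer $0$, and as before it is the monolith.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

The algorithm is recursive, and the depth of the recursion depends only on the family. We first describe the families on which it calls itself.

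Let $E\in\F$, and let $\phi:E\to E$ be any map with $\phi\circ\phi=\phi$. The \emph{retract} $E^\phi$ has universe $\phi(E)$, and it has one basic operation $\phi\circ f$ for each term $f$ of $\F$. It is \emph{proper} if $\phi(E)\ne E$. Nonempty subalgebras are retracts, and we identify $E$ with $E^{\rm id}$. The map $f\mapsto\phi\circ f$ is a minion homomorphism (compare~\cite{BOP}). So conditions (H), (W) and (P) pass to families of retracts, as does the property that a given term is NU or Mal'tsev. They also survive the addition of further idempotent operations.

For $D\in\F$ and a stable term $t$ we define three families.
\begin{itemize}
\item $\F^{-D}$ consists of the members of $\F$ other than $D$, and of the proper retracts of all members.
\item $\F_t$ consists of the retracts $E_c=E^{t_c}$, for $E\in\F$ and $c\in E$. Note that $E_c=E$ if $c$ is a pole of $t$, and $|E_c|<|E|$ otherwise.
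\item $\F_t^+$ has one member for each pair $(E,c)$. It is $E_c$ with an additional operation $t(c,f(c,x_1,\dots,x_n))$ for every \emph{admissible} term $f(x_0,\dots,x_n)$. A term is admissible if this operation is idempotent on $t_c(E)$ for all pairs $(E,c)$.
\end{itemize}

The following three lemmas are proved in the subsections below.

\begin{lem}\label{shrink}
Let $\C$ be $\cl{FL}$, $\FNL$ or $\FNC$. Let $t$ be stable and not the first projection on $D\in\F$. If $\F^{-D}$ and at least one of $\F_t,\F_t^+$ are $\C$-solvable, then so is $\F$.
\end{lem}

\begin{lem}\label{nu}
A family all of whose members are NU is $\FNL$-solvable. If it also satisfies {\rm(P)}, it is $\cl{FL}$-solvable.
\end{lem}

\begin{lem}\label{maltsev}
A family with a term that is Mal'tsev on all members is $\FNC$-solvable.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix one of the three parts. Its hypothesis implies (H) and passes to all the families defined above. We consider pairs $(\F,m)$, where $\F$ satisfies the hypothesis and $m$ is an arbitrary ternary term. A member is \emph{basic} if it is NU or $m$ is Mal'tsev on it. In a derived family, $m$ denotes the basic operation induced by $m$. So basic members give rise only to basic members.

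\medskip\noindent\emph{Families in which all members are basic.}
In parts 2 and 3, a member with a Mal'tsev term generates a variety that is congruence modular and meet-semidistributive, hence distributive. It therefore has a majority term~\cite{Pix}. So all members are NU, and Lemma~\ref{nu} applies.

In part 1 we use induction on the largest size of a non-NU member, and then on the number of non-NU members of that size. If there is none, Lemma~\ref{nu} applies. Otherwise let $D$ be a largest one, and let $f$ be a term that is NU on all NU members. By Lemma~\ref{star}(a), some product $w$ of defects of $f$ does not vanish on $D$. The term $t=w^\omega$ is the first projection on the NU members. So each member of $\F_t$ is a singleton or a retract of an algebra on which $m$ is Mal'tsev, and Lemma~\ref{maltsev} applies to $\F_t$. The induction hypothesis applies to $\F^{-D}$, and Lemma~\ref{shrink} finishes this case.

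\medskip\noindent\emph{The general case.}
Let $s$ be the largest size of a non-basic member, and put
\[W=\sum_{E\text{ non-basic},\ |E|=s}\bigl(1+|\{c\in E: c\text{ is not absorbing}\}|\bigr).\]
We use induction on $(s,W)$, ordered lexicographically. Let $D$ be non-basic of size $s$; in particular $s>1$. The induction hypothesis applies to $(\F^{-D},m)$. There are three cases.

\smallskip\noindent\emph{Case 1. $D$ is reducible.}

There is a stable $t$ that has no pole in $D$ and is not the first projection on $D$. The non-basic members of $\F_t$ of size at least $s$ are non-basic members of $\F$ other than $D$. So the induction hypothesis applies to $\F_t$, and we use Lemma~\ref{shrink}.

\smallskip\noindent\emph{Case 2. $D$ is not reducible and has a unit $a$ that is not absorbing.}

Among the stable terms having $a\in D$ as a pole, choose $t$ to minimize $\sum_{E\in\F}\sum_{c\in E}|t_c(E)|$. It is not the first projection on $D$. Let $h$ be any binary term with pole $a\in D$. Then $(t\cdot h\cdot t)^\omega$ is stable, has $a$ as a pole, and has ranges contained in those of $t$. By minimality,
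\begin{equation}\label{min}
(t\cdot h\cdot t)^\omega_c\text{ is the identity on }t_c(E)\qquad(E\in\F,\ c\in E).
\end{equation}
In particular, every pole of $t$, in any member, is a pole of $h$. Apply this to $h=q$ and to $h=\bar q$, where $q$ is a stable term witnessing the unit $a$. Lemma~\ref{pole}(b), applied to $q$, shows that $t$ has at most one pole in each member.

Now take $f$ from Lemma~\ref{tame} and put $h(x_0,x)=f(x_0,x,\dots,x)$. Then $h_a$ is the identity on $D$. Write $(t\cdot h\cdot t)^\omega=(t\cdot h\cdot t)^N$ and define
\[f'(x_0,\mathbf x)=(t\cdot h\cdot t)^{N-1}\bigl(x_0,\,t(x_0,f(x_0,\mathbf x))\bigr).\]
By~\eqref{min}, $f'$ is admissible. In the member of $\F_t^+$ indexed by $(D,a)$ it induces the operation $f(a,\mathbf x)$, because $t_a$ and $h_a$ are the identity on $D$. So $a$ is absorbing in that member.

A non-basic member of $\F_t^+$ of size at least $s$ is indexed by a non-basic $E$ of size $s$ and the unique pole of $t$ in $E$. It has all the operations of $E$, and so keeps all its absorbing elements. For $E=D$ it has gained one. Thus the induction hypothesis applies to $\F_t^+$, and we use Lemma~\ref{shrink}.

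\smallskip\noindent\emph{Case 3. $D$ is not reducible and all its units are absorbing.}

Take $m'$ from Lemma~\ref{malt}. With $m'$ in place of $m$, basic members remain basic and $D$ becomes basic. The induction hypothesis applies to $(\F,m')$.
\end{proof}

It remains to prove the three lemmas. Procedures {\tt Collapse} and {\tt Shrink} prove Lemma~\ref{shrink}, procedure {\tt NU-solve} proves Lemma~\ref{nu}, and the last four procedures prove Lemma~\ref{maltsev}.

\subsection{Procedure {\tt Collapse}}

Let $t$ and $D$ be as in Lemma~\ref{shrink}. By Lemma~\ref{pole}(a), fix $b\in D$ such that $c\mapsto t(c,b)$ is not injective on $D$.

An $r$-ary \emph{polymorphism} of an instance $\I$ is a system $g=(g_u)$ of operations $g_u:D_u^r\to D_u$ which, applied coordinatewise, preserves every constraint. A unary one is an \emph{endomorphism}. We call $g$ \emph{local} if $g_u(c,\mathbf x)\in t_c(D_u)$ for all $u,c,\mathbf x$.

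The procedure receives $\I$ and a variable $v$ with $D_v=D$. It returns one of two things:
\begin{itemize}
\item an endomorphism $\phi$ such that $\phi_v$ is not injective; or
\item a proper, possibly empty, subuniverse of $D$ that contains $w_v$ for every solution $w$.
\end{itemize}

We need a version of Mar\'oti's auxiliary instance. Let $g$ be a local polymorphism of arity $r+1\ge2$, and let $d\in D$. The instance $\I[g,d]$ has a variable $(u,c,\mathbf x)$ with domain $t_c(D_u)$ for each variable $u$ of $\I$, each $c\in D_u$ and each $\mathbf x\in D_u^{r-1}$. Its constraints are of two kinds.
\begin{itemize}
\item For each constraint $((u_1,\dots,u_k),S)$ of $\I$ and all $\mathbf c,\mathbf s^1,\dots,\mathbf s^{r-1}\in S$, it imposes the relation $S\cap\prod_i t_{c_i}(D_{u_i})$ on the variables $(u_i,c_i,s_i^1,\dots,s_i^{r-1})$, $i\in[k]$.
\item It requires each variable $(v,c,\mathbf x)$ to take the value $g_v(c,d,\mathbf x)$.
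\end{itemize}
Since $\mathbf c\in S$, the relations of the first kind are closed under all operations $t(\mathbf c,f(\mathbf c,\cdot,\dots,\cdot))$. So $\I[g,d]$ is an instance of both $\csp(\F_t)$ and $\csp(\F_t^+)$. Its solutions are exactly the $r$-ary local polymorphisms $g'$ of $\I$ with $g'_v(c,\mathbf x)=g_v(c,d,\mathbf x)$.

\begin{tabbing}
{\bf Procedure} {\tt Collapse}$(\I,v)$\\
{\em Step 2.2}\quad\=\quad\=\quad\=\kill
{\em Step 1}\>{\bf set} $G:=D$\\
{\em Step 2}\>{\bf while} $G$ generates $D$ {\bf do}\\
\>\>(let $G=\{b_1,\dots,b_r\}$, and let $f$ be a fixed term with $f(b_1,\dots,b_r)=b$)\\
{\em Step 2.1}\>\>{\bf set} $g^0_u(c,x_1,\dots,x_r):=t(c,f(x_1,\dots,x_r))$ for all $u$\\
{\em Step 2.2}\>\>{\bf for} $j=1,\dots,r$ {\bf do}\\
\>\>\>{\bf if} $\I[g^{j-1},b_j]$ has a solution {\bf then} let $g^j$ be one\\
\>\>\>{\bf else} remove $b_j$ from $G$ and go to Step 2\\
{\em Step 2.3}\>\>{\bf return} $g^r$\\
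{\em Step 3}\>{\bf return} the subuniverse generated by $G$
\end{tabbing}

We check correctness. Every $g^j$ is a local polymorphism, and
\[g^j_v(c,x_{j+1},\dots,x_r)=t(c,f(b_1,\dots,b_j,x_{j+1},\dots,x_r)).\]
So Step 2.3 returns an endomorphism with $g^r_v(c)=t(c,b)$, which is not injective. If $\I$ has a solution $w$ with $w_v=b_j$, then $g'_u(c,\mathbf x)=g^{j-1}_u(c,w_u,\mathbf x)$ is a solution of $\I[g^{j-1},b_j]$. Hence a value is removed from $G$ only if no solution takes it at $v$, and the output of Step 3 is as claimed.

The procedure solves at most $|D|^2$ auxiliary instances. Since $r\le|D|$, each has polynomial size and is built in logarithmic space. So {\tt Collapse} is in $\C$.

\subsection{Procedure {\tt Shrink}}

This procedure solves an instance $\I$ of $\csp(\F)$ by reducing it to one of $\csp(\F^{-D})$. Let $N$ be the largest size of a member of $\F$.

\begin{tabbing}
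{\bf Procedure} {\tt Shrink}$(\I)$\\
{\em Step 1}\quad\=\quad\=\kill
{\em Step 1}\>{\bf for each} $v$ with $D_v=D$, in parallel, call {\tt Collapse}$(\I,v)$\\
{\em Step 2}\>{\bf if} some call returns the empty set {\bf then return} ``no''\\
{\em Step 3}\>let $\psi$ be the composition of all the endomorphisms returned; {\bf set} $\phi:=\psi^{N!}$\\
{\em Step 4}\>{\bf for each} variable $u$ {\bf do}\\
\>\>{\bf if} $D_u=D$ and $\phi_u$ is the identity {\bf then} let $D'_u$ be the subalgebra returned for $u$\\
\>\>{\bf else set} $D'_u:=D_u^{\phi_u}$\\
{\em Step 5}\>restrict all constraints to the domains $D'_u$ and solve the resulting instance $\I'$
\end{tabbing}

The system $\phi$ is an endomorphism with $\phi\circ\phi=\phi$; it is the identity if no endomorphism was returned. If the call for $v$ returned an endomorphism, then $\phi_v$ is not injective, as it is a composition of self-maps of a finite set one of which is not injective. So Step 4 is well defined and every $D'_u$ belongs to $\F^{-D}$.

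For each term $f$, the operations $\phi_u\circ f$ preserve the constraints of $\I$ and the sets $D'_u$. Thus $\I'$ is an instance of $\csp(\F^{-D})$. Its solutions are solutions of $\I$. Conversely, let $w$ be a solution of $\I$. Then $\phi(w)$ is also one, so it lies in all the subuniverses returned in Step 1. Hence it is a solution of $\I'$.

Step 3 multiplies, for each variable, a list of self-maps of a bounded set, which takes logarithmic space. So {\tt Shrink} is in $\C$. This proves Lemma~\ref{shrink}.\qed

\subsection{Procedure {\tt NU-solve}}

Let $\F$ be as in Lemma~\ref{nu}. Close it under nonempty subalgebras, and fix a common NU term of arity $k$ by Lemma~\ref{star}(b).

We first decide satisfiability. By the Baker--Pixley theorem~\cite{BP}, each constraint is equivalent to the conjunction of its projections on fewer than $k$ positions. Let $\Omega$ be the product of the members of $\F$, and let $\Delta$ be the finite set of all subuniverses of $\Omega^j$ for $j<k$. Replacing each of these projections by its preimage in a power of $\Omega$ reduces the problem to $\csp(\Delta)$ in logarithmic space. We now use two theorems about a finite language $\Delta$ on a finite domain.
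\begin{itemize}
\item If $\Delta$ has an NU polymorphism, then the complement of $\csp(\Delta)$ is definable in linear Datalog, and so $\csp(\Delta)\in\cl{NL}$~\cite{BKW}.
\item If the complement of $\csp(\Delta)$ is definable in linear Datalog and $\Delta$ has Hagemann--Mitschke polymorphisms, then it is definable in symmetric Datalog, and so $\csp(\Delta)\in\cl L$~\cite{Kaz}.
\end{itemize}

It remains to find a solution in logarithmic space, using satisfiability as an oracle. We need the following case of Zhuk's results.

\begin{lem}[Zhuk~\cite{Strong}]\label{strong}
Let $D$ be an NU algebra with $|D|>1$. There is a set $\mathcal S$ of subuniverses of $D$, containing a proper nonempty one, such that the following hold for every subdirect $R\le D^n$.
\begin{enumerate}
\item[(a)] If $n=2$ and $B\in\mathcal S$, then $\pr_1(R\cap(D\times B))\in\mathcal S$.
\item[(b)] Let $n\ge3$ and $B_1,\dots,B_n\in\mathcal S$. If $R$ meets every product obtained from $B_1\times\dots\times B_n$ by replacing one factor with $D$, then $R$ meets $B_1\times\dots\times B_n$.
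\end{enumerate}
\end{lem}

To read this off from~\cite{Strong}, note that an NU algebra has no nontrivial affine or essentially unary quotient of a subalgebra. So by Theorem~3.3 and Lemma~3.4 there, $D$ has a nontrivial strong subuniverse that is binary absorbing, central or PC. Choose it of type PC only if there is no nontrivial central one, and let $\mathcal S$ consist of the strong subuniverses of the chosen type. Statements (a) and (b) are then parts (2) and (3) of Theorem~3.5.

\begin{tabbing}
{\bf Procedure} {\tt NU-solve}$(\I)$\\
{\em Step 2.3}\quad\=\quad\=\quad\=\kill
{\em Step 1}\>{\bf if} $\I$ has no solution {\bf then return} ``no''\\
{\em Step 2}\>{\bf for each} $D\in\F$ with $|D|>1$, in order of non-increasing size, {\bf do}\\
\>\>(let $\mathcal S$ be as in Lemma~\ref{strong}, and fix a proper nonempty $B\in\mathcal S$)\\
{\em Step 2.1}\>\>restrict every domain to the values taken in solutions\\
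\>\>(let $V$ be the set of variables whose domain is now $D$)\\
{\em Step 2.2}\>\>{\bf for} $v,u\in V$ {\bf set} $B_{v,u}:=\{w_u: w\text{ is a solution and }w_v\in B\}$\\
{\em Step 2.3}\>\>{\bf for} $u\in V$, let $\nu(u)$ be the first $v\in V$ with $B_{v,u}\ne D$,\\
\>\>\>and restrict the domain of $u$ to $B_u:=B_{\nu(u),u}$\\
{\em Step 3}\>{\bf return} the assignment given by the domains, which are now singletons
\end{tabbing}

The variable $\nu(u)$ exists because $B_{u,u}=B$. Each $B_u$ is nonempty, and it belongs to $\mathcal S$ by Lemma~\ref{strong}(a).

Any two of the restrictions in Step 2.3 are met by a common solution. This is clear if $\nu(u)=\nu(u')$. If $\nu(u)<\nu(u')$, then $B_{\nu(u),u'}=D$. So some solution has $w_{\nu(u)}\in B$ and $w_{u'}\in B_{u'}$, and it also has $w_u\in B_u$. Now apply Lemma~\ref{strong}(b) to projections of the solution set. By induction on the number of restrictions, all of them are met by a common solution.

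After the round for $D$, no variable has domain $D$. Domains change only to smaller ones, which come later in the order, so at the end all are singletons. There are boundedly many rounds, and each takes logarithmic space with the oracle. This proves Lemma~\ref{nu}.\qed

\subsection{Procedure {\tt Find}}

From now on we prove Lemma~\ref{maltsev}. We discard all operations except the Mal'tsev operation $m$. The algebras that occur as coordinates of relations will belong to a fixed finite set closed under subalgebras. Every homomorphism we use on a relation depends on boundedly many coordinates.

Suppose we have generators of a relation $S$ and a homomorphism $e$ from $S$ to an algebra $E$ of bounded size. Then we can compute one preimage of each element of $e(S)$. We keep one generator for each value, and $|E|$ times apply $m$ to all triples of kept tuples, keeping one result for each new value. We call this \emph{closure}. It takes logarithmic space.

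Procedure {\tt Find} receives generators of $S$, a homomorphism $e$ as above, and surjective homomorphisms $h_i:S\to D$, $i\in P$, onto a fixed simple algebra with $|D|>1$. It also receives target values $c$ and $b_i$. It returns some $s\in S$ with $e(s)=c$ and $h_i(s)=b_i$ for all $i$, or ``no'' if there is none.

By closure, choose $\tau(x)\in S$ with $e(\tau(x))=x$ for each $x\in e(S)$. If $c\notin e(S)$, return ``no''. Otherwise put $u=\tau(c)$ and $y\circ z=m(y,u,z)$. Iterated products are always evaluated along a balanced binary tree, and the empty $\circ$-product is $u$.

\smallskip\noindent\emph{Case 1. $D=(\mathbb Z_p;x-y+z)$.}

Write $h=(h_i):S\to\mathbb Z_p^P$. List the pairs $(\tau(e(g)),g)$ for the generators $g$, and the pairs $(\tau(m(x,y,z)),m(\tau x,\tau y,\tau z))$ for $x,y,z\in e(S)$. The two entries of each listed pair $(y_l,z_l)$ have the same value of $e$. Let $K$ be the span of the vectors $h(z_l)-h(y_l)$.

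The set of all $s\in S$ with $h(s)-h(\tau(e(s)))\in K$ contains the generators and is closed under $m$, so it is $S$. Hence the answer is ``no'' unless
\[(b_i)_{i\in P}-h(u)=\sum_l\lambda_l\,(h(z_l)-h(y_l))\]
has a solution with $0\le\lambda_l<p$. If it does, return the $\circ$-product of $\lambda_l$ copies of $m(u,y_l,z_l)$ for each $l$. Each factor has $e$-value $c$ and adds $h(z_l)-h(y_l)$ to $h(u)$, so this tuple is as required.

\smallskip\noindent\emph{Case 2. $D$ is polynomially complete.}

Since congruences permute and $D$ is simple, for every homomorphism $f$ on $S$ either $h_i$ factors through $f$, or $(f,h_i)$ maps $S$ onto $f(S)\times D$. Discard the $h_i$ that factor through $e$, and among the rest keep one for each kernel. This is decided by closure. Let $P'$ be the set of indices kept. The values of $e$ and of the $h_i$ with $i\in P'$ determine the values of all the $h_i$.

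Let $i\in P'$ be such that $a=h_i(u)$ differs from $b=b_i$. For each $f\in\{e\}\cup\{h_j:j\in P'\setminus\{i\}\}$, find by closure a tuple $x^f$ with $f(x^f)=f(u)$ and $h_i(x^f)=b$. Take a polynomial of $D$ that maps $(b,b)$ to $b$ and maps $(a,a),(a,b),(b,a)$ to $a$. Lift its constants along $h_i$ to obtain a polynomial $q$ of $S$, and put
\[x\star y=m\bigl(m(q(x,y),q(x,u),q(u,u)),\,q(u,y),\,u\bigr).\]
For any homomorphism $f$, the Mal'tsev identities give $f(x\star y)=f(u)$ whenever $f(x)=f(u)$ or $f(y)=f(u)$. Also $h_i(x\star y)=b$ whenever $h_i(x)=h_i(y)=b$. So the $\star$-product $u^i$ of the tuples $x^f$ has $h_i(u^i)=b_i$, and it agrees with $u$ under $e$ and under all other $h_j$ with $j\in P'$.

The $\circ$-product of the tuples $u^i$ therefore meets the targets for $e$ and for $P'$. Return it if it meets all the targets, and ``no'' otherwise.

\smallskip
In each coordinate, a balanced product is a formula of logarithmic depth over a bounded set. Linear systems over $\mathbb Z_p$ can be solved in $\FNC$~\cite{BGH,Mul}. So {\tt Find} is in $\FNC$.

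\subsection{Procedure {\tt Pin}}

This procedure receives a representation of $R$ and values $a_i$ for $i$ in a set $P$ of coordinates. It returns a representation of $\{r\in R:r_i=a_i\text{ for all }i\in P\}$.

It has one round for each possible coordinate algebra $A$ with $|A|>1$, in order of non-increasing size. Before each round, and at the end, it returns the empty set if $a_i\notin\pr_iR$ for some $i\in P$. In the round for $A$, fix a homomorphism $h$ from $A$ onto a simple algebra with more than one element. Let $P_A=\{i\in P:\pr_iR=A\}$, and replace $R$ by
\[R'=\{r\in R:h(r_i)=h(a_i)\text{ for all }i\in P_A\}.\]

To obtain a representation of $R'$, call {\tt Find} for all triples $(j,a,b)$ in parallel. The call is on $S=\theta_{j-1}$, whose generators are given by Lemma~\ref{gen}. It uses $e(r,r')=(r_j,r'_j)$ with target $(a,b)$. For each $i\in P_A$ it uses the two homomorphisms $h(r_i)$ and $h(r'_i)$, both with target $h(a_i)$. These are surjective because $S$ contains the diagonal. The call returns a pair in $R'$ witnessing $(j,a,b)$ exactly when there is one.

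After this round no coordinate in $P$ has projection $A$. So at the end all these projections are singletons, and the output is correct. There are boundedly many rounds, so {\tt Pin} is in $\FNC$.

Three further operations on representations follow, all in $\FNC$.

\smallskip\noindent\emph{Reordering and projecting.}
To find a witness for $(i,a,b)$ in a new order of the coordinates, take $u\in R$ with $u_i=a$. Pin the new predecessors of $i$ to their values in $u$, and pin $i$ to $b$. By~\eqref{transfer}, this succeeds exactly when the triple is in the new signature. A representation of the projection onto an initial segment is obtained by truncating the tuples.

\smallskip\noindent\emph{Adding coordinates.}
Appending the value of a homomorphism as a new last coordinate adds only triples $(i,a,a)$ to the signature. Closure finds witnesses for them. Polynomially many coordinates can be appended at once.

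\smallskip\noindent\emph{Lifting.}
Given also a representation of some $X'\le\pr_{[j]}R$, we compute one of $R'=\{r\in R:\pr_{[j]}r\in X'\}$. Use {\tt Pin} to extend each tuple in the representation of $X'$ to a tuple of $R$. These tuples witness the part of $\sig R'$ with $i\le j$. They generate a subalgebra $L\le R'$ with $\pr_{[j]}L=X'$.

Now let $i>j$. By closure, choose one tuple $\ell\in L$ for each value in $\pr_iL$. For each chosen $\ell$ and each $a$, pin $[j]$ to its values in $\ell$ and pin $i$ to $a$. This finds a tuple $u\in R'$ with $u_i=a$ whenever some $r\in R'$ has $r_i=a$. Indeed, take $\ell'\in L$ agreeing with $r$ on $[j]$, and take the chosen $\ell$ with $\ell_i=\ell'_i$; then $m(\ell,\ell',r)$ meets the pins. Finally, pin $[i-1]$ to its values in $u$ and pin $i$ to $b$. By~\eqref{transfer}, this gives a witness for $(i,a,b)$ whenever that triple is in $\sig R'$.

\subsection{Procedure {\tt Cut}}

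Fix a primitive pair $(A,B)$. The procedure receives a representation of $R$ and surjective homomorphisms $\pi_l:R\to A$ for $l\in T$. It returns a representation of some $R'\le R$ such that
\begin{enumerate}
\item[(i)] $R'$ contains every $r\in R$ with $\pi_l(r)\in B$ for all $l\in T$;
\item[(ii)] $\pi_l(R')\ne A$ for \emph{every} $l\in T$.
\end{enumerate}

We follow the three cases of Lemma~\ref{prim}. In each case we add some homomorphisms as initial coordinates, and let $X$ be the projection of $R$ onto them. We define $X'\le X$ by conditions that hold whenever all $\pi_l(r)$ lie in $B$, and we turn a representation of $X$ into one of $X'$. Lifting $X'$ and removing the added coordinates then gives $R'$, and (i) holds.

In the first two cases, fix a map $\rho:A\to B$ that is the identity on $B$ and satisfies $\rho(x)\mathrel\alpha x$.

\smallskip\noindent\emph{Case (I).}
Choose $I\subseteq T$ containing one index for each kernel of the $\pi_l$. Let $X$ be the image of $R$ in $A^I$, and let $X'=X\cap B^I$. By Lemma~\ref{jon}(b), applying $\rho$ in every coordinate maps $X$ into $X'$. It sends a pair in $X$ that witnesses a triple of $\sig X'$ to a pair in $X'$ that witnesses the same triple. So it turns a representation of $X$ into one of $X'$.

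Every $\pi_l$ equals $\sigma\circ\pi_i$ for some $i\in I$ and some automorphism $\sigma$ of $A$. Hence $\pi_l(R')\subseteq\sigma(B)$, which proves (ii).

\smallskip\noindent\emph{Case (II).}
Let $\bar\pi_l:R\to A/\alpha$ be induced by $\pi_l$. Take as coordinates first all the $\bar\pi_l$ and then all the $\pi_l$. The pairs $(a,b)$ in the signature at the coordinate $\pi_l$ form a congruence of $A$ below $\alpha$. Let $I$ be the set of those $l$ for which it is $\alpha$. For $l\notin I$ it is $0$, so $\pi_l$ is determined by the earlier coordinates.

Let $X$ be the image of $R$ in $(A/\alpha)^T\times A^I$, and let $X'$ consist of its tuples whose $I$-coordinates lie in $B$. Using~\eqref{transfer} on the $I$-coordinates in order, we can move them to arbitrary elements of their $\alpha$-classes while staying in $X$. So applying $\rho$ to the $I$-coordinates maps $X$ into $X'$. As in Case (I), this turns a representation of $X$ into one of $X'$.

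To prove (ii), regard all these maps as defined on $R'$. Since $B$ is a transversal of $\alpha$, the $\bar\pi_l$ determine the $\pi_l$ with $l\in I$, and hence all the $\pi_l$. Suppose $\pi_j(R')=A$. Choose a minimal $J\subseteq T$ with $\bigwedge_{l\in J}\ker\bar\pi_l\le\ker\pi_j$. Since $\gamma=\alpha$, Lemma~\ref{jon}(a) gives $\ker\bar\pi_l\le\ker\bar\pi_j$ for all $l\in J$. The first of these congruences has at most $|A/\alpha|$ classes and the second has exactly that many, so they are equal. As $J$ is nonempty, $\ker\bar\pi_j\le\ker\pi_j$. This contradicts $\alpha\ne0$.

\smallskip\noindent\emph{Case (III).}
Let $\rho_1,\rho_2:A\to B$ be the homomorphisms that are the identity on $B$ and have kernels $\gamma$ and $\alpha$. Then $\rho_1(x)\mathrel\mu\rho_2(x)$ for all $x$. Since $\alpha\wedge\gamma=0$, we have $x\in B$ if and only if $\rho_1(x)=\rho_2(x)$.

Among the maps $\rho_1\pi_l$ and $\rho_2\pi_l$, choose one for each kernel, and call the chosen maps $g_v$, $v\in V$. Let $X$ be the image of $R$ in $B^V$. The condition $\pi_l(r)\in B$ becomes an equation $x_v=\sigma_l(x_u)$, where $u,v\in V$ and $\sigma_l$ is an automorphism of $B$. Modulo $\mu$, this equation holds throughout $X$.

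Regard these equations as the edges of a graph on $V$, and compute a rooted spanning forest. Let $o(v)$ be the root of the tree containing $v$. Composing automorphisms along paths, we rewrite the equations of the forest as $x_v=\tau_v(x_{o(v)})$ for $v\in V$. They define $X'$. Automorphisms preserve $\mu$, so these equations also hold modulo $\mu$ throughout $X$. By Lemma~\ref{jon}(b), the map
\[x\mapsto(\tau_v(x_{o(v)}))_{v\in V}\]
sends $X$ into $X'$.

Order the roots first. Then this map turns a representation of $X$ into one of $X'$. It leaves the root coordinates unchanged, so it preserves witnesses there. At any other coordinate $v$, the signature of $X'$ has only triples $(v,a,a)$. Such a triple is witnessed by the image of any tuple with value $\tau_v^{-1}(a)$ at $o(v)$.

On $R'$, all maps $g_v$ in one tree have the same kernel. Hence so do $\rho_1\pi_l$ and $\rho_2\pi_l$, for every $l\in T$. Since $\alpha\ne\gamma$, this proves (ii).

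\smallskip
In each case we use boundedly many rounds of parallel calls to {\tt Pin} and to closure. Spanning forests and products along paths are computable in logarithmic space~\cite{Rei}. So {\tt Cut} is in $\FNC$.

\subsection{Procedure {\tt Maltsev-solve}}

Given an instance $\I$, let $R$ be the direct product of all its domains and all its constraint relations. If a relation is empty we answer ``no''. Otherwise we obtain a representation of $R$ by fixing a tuple in every factor and letting one factor at a time range over its list.

For each occurrence $l$ of a variable $v$ in a constraint, let $f_l:R\to D_v^2$ be the projection onto the coordinate of that occurrence and the coordinate of $v$. The solutions of $\I$ correspond to the tuples that every $f_l$ maps into the diagonal.

\begin{tabbing}
{\bf Procedure} {\tt Maltsev-solve}$(\I)$\\
{\em Step 2.3}\quad\=\quad\=\quad\=\kill
{\em Step 1}\>compute a representation of $R$ as above\\
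{\em Step 2}\>{\bf for each} $D\in\F$ and each $C\le D^2$ not contained in the diagonal,\\
\>in order of non-increasing $|C|$, {\bf do}\\
{\em Step 2.1}\>\>{\bf set} $T:=\{l:f_l(R)=C\}$; {\bf if} $T=\emptyset$ go on to the next $C$\\
{\em Step 2.2}\>\>{\bf if} $C$ is disjoint from the diagonal {\bf then return} ``no''\\
{\em Step 2.3}\>\>let $M$ be a maximal proper subuniverse of $C$ containing its diagonal pairs;\\
\>\>let $\kappa$ be the largest congruence of $C$ such that $M$ is a union of $\kappa$-classes\\
{\em Step 2.4}\>\>replace $R$ by the output of {\tt Cut} for $(C/\kappa,M/\kappa)$ and the maps $f_l/\kappa$, $l\in T$\\
{\em Step 3}\>{\bf return} the values of the variables in any tuple of $R$, or ``no'' if $R$ is empty
\end{tabbing}

The pair $(C/\kappa,M/\kappa)$ is primitive by the choice of $\kappa$. By (i), no solution is ever removed from $R$. By (ii), after the round for $C$ no $f_l$ has image $C$. Images change only to smaller ones, so at the end all of them lie in the diagonal, and $R$ corresponds exactly to the set of solutions. The number of rounds is bounded and each is in $\FNC$. This proves Lemma~\ref{maltsev}, and with it Theorem~\ref{main}.\qed

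\medskip
We finish with the consequences announced in the introduction. The first strengthens the main theorems of~\cite{Dal} and~\cite{IMMVW} on tractability. It follows from Theorem~\ref{main}(1) and Example~\ref{ex:gmm}, since an algebra with an edge term is Horn-free.

\begin{cor}
If $\varphi$ is a GMM operation or an edge operation on a finite set, then $\csp(\inv(\varphi))$ is in $\NC$, and a solution can be computed in $\FNC$.\qed
\end{cor}

For an arbitrary language $\Gamma$ on a finite set $A$, choose a unary polymorphism $\varepsilon=\varepsilon\circ\varepsilon$ with minimal range. Let $A_\Gamma$ be the algebra on $\varepsilon(A)$ formed by all idempotent operations that preserve the restrictions of the relations of $\Gamma$. An instance has a solution if and only if it has one in $\varepsilon(A)$. So Theorem~\ref{main}, applied to $\{A_\Gamma\}$, gives upper bounds for $\csp(\Gamma)$. They match the known lower bounds.

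\begin{cor}
Let $\Gamma$ be a finite language on a finite set. Hardness below is under logspace reductions.
\begin{enumerate}
\item If $A_\Gamma$ satisfies {\rm(H)}, then $\csp(\Gamma)\in\NC$. Otherwise $\csp(\Gamma)$ is $\cl P$-hard.
\item If $A_\Gamma$ satisfies {\rm(H)} and {\rm(W)}, then $\csp(\Gamma)\in\cl{NL}$. Otherwise it is $\cl{Mod}_p\cl L$-hard for some prime $p$.
\item If $A_\Gamma$ satisfies {\rm(W)} and {\rm(P)}, then $\csp(\Gamma)\in\cl L$. Otherwise it is $\cl{NL}$-hard, or $\cl{Mod}_p\cl L$-hard for some prime $p$.
\end{enumerate}
In particular, $\csp(\Gamma)$ is in $\NC$, or $\cl P$-complete, or $\cl{NP}$-complete.
\end{cor}

\begin{proof}
The upper bounds are Theorem~\ref{main}. If (H) fails, then $\Gamma$ primitively positively constructs Horn $3$-satisfiability, and so $\csp(\Gamma)$ is $\cl P$-hard~\cite{BOP}. It is then also $\cl{Mod}_p\cl L$-hard.

Larose and Tesson~\cite{LT} proved that $\csp(\Gamma)$ is hard for $\cl{NP}$, for some $\cl{Mod}_p\cl L$, for $\cl{NL}$, or for $\cl P$ when the variety generated by $A_\Gamma$ admits type $\mathbf1$, $\mathbf2$, $\mathbf4$ or $\mathbf5$, respectively. If (W) fails, this variety admits type $\mathbf1$ or $\mathbf2$. If (P) fails, it admits type $\mathbf1$, $\mathbf4$ or $\mathbf5$. This gives the remaining lower bounds. The last sentence follows from part 1 and the dichotomy theorem~\cite{Bul,Zhuk}.
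\end{proof}

\end{document}
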